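# Random Walks on Polytopes of Small Corank: Exact Asymptotics and Superpolynomial Bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T(n,r)$ be the worst-case expected number of Random-Edge pivots on a simple polytope with $n$ facets and dimension $n-r$. For fixed $r$ we prove that $T(n,r)=(1+o(1))\ln^r n/r!$, which gives the exact form of Milatz's lower bound $\Omega(\log^r n)$. This behavior breaks down when $r$ grows even very slowly. For $C\log\log n\le r\le n^c$ we prove that $T(n,r)=n^{\Theta(r)}$, so the walk can visit a fixed power of the largest possible number of vertices.

## 1 Introduction

The Random-Edge simplex algorithm walks on the graph of a simple polytope, always following a uniformly random improving edge. A polytope with $n$ facets and dimension $n-r$ has *corank* $r$. We write $T(n,r)$ for the largest expected number of pivots over all such simple polytopes, generic linear objectives and starting vertices.

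Gärtner et al. [4] described the walk as a process on one line and $n$ points in $\mathbb R^r$, and proved $T(n,2)=\Theta(\log^2n)$. Milatz [7] extended their upper bound to unique sink orientations. After the bound $T(n,3)=\Omega(\log^3n)$ of Tschirschnitz [9], Milatz [8] proved
$$T(n,r)\ge(1-o(1))\frac{\ln^rn}{r!^3}$$
for every fixed $r$. For abstract orientations of grids he obtained the constant $1/r!$. He asked for upper bounds, and whether the performance has a threshold as $r$ grows. The superpolynomial bounds for linear programs [3] and abstract cubes [5, 6] use a corank polynomial in $n$.

**Our results.** For fixed corank we determine $T(n,r)$ asymptotically.

**Theorem 1.** *For every fixed $r\ge1$,*
$$T(n,r)=\frac{\ln^rn}{r!}+O\big(\ln^{r-1}n\,(\ln\ln n)^2\big).$$
*The lower bound is attained on grid polytopes, that is, combinatorial products of simplices. The upper bound holds for every acyclic orientation of a simple polytope with a unique sink in each face.*

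For growing corank the answer is very different.

**Theorem 2.** *There are constants $c,C,r_0>0$ such that, for $r_0\le r\le n^c$,*
$$T(n,r)\ge\min\big\{2^{2^{cr}},\,n^{cr}\big\}.$$
*As there are at most $n^r$ vertices, $T(n,r)=n^{\Theta(r)}$ for $C\ln\ln n\le r\le n^c$ and large $n$.*

Thus $O(\log\log n)$ equations in $n$ nonnegative variables suffice to make Random-Edge superpolynomial.

**Ideas from earlier work.** The nested restarts of Section 2 follow [8]. Measuring progress by vertices of small out-degree comes from [4, 7], and Lemma 4 uses the blow-up argument of Erdős [2]. Lemma 3 is a variant of the linear program of a Markov decision process, related to deformed products [1]. Our fuses are modelled on the cycle gadgets of [3], where fast pivots keep undoing slow ones.

## 2 Prelude: Networks and walks on grids

**Weighted walks.** We write polytopes as $\{x\ge0:Ax=b\}$, call the variables *columns*, and maximize. Our polytopes are *non-degenerate*: every feasible point has at least as many positive coordinates as there are equations.

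In each *step* of a weighted walk we draw a column, or possibly nothing, from a fixed distribution. The column enters the basis if its reduced cost is positive. If the reduced cost is zero, an adversary decides.

Suppose that column $j$ has probability $w_j/G$, with $w_j$ a positive integer. Replace it by $w_j$ identical copies and perturb the objective generically. The new program is non-degenerate and has at most $G$ columns. Drawing its columns uniformly gives Random-Edge with idle steps, and this process projects to the weighted walk. So it suffices to prove lower bounds for weighted walks.

**Networks.** A *network* consists of non-degenerate polytopes $P_i=\{x_i\ge0:A_ix_i=b_i\}$, called *modules*, with objectives
$$f_i(x_i;z)=\Big\langle c_i+\sum_kz_kg_{ik},\,x_i\Big\rangle .$$
We require the matrix $\Gamma_{ik}=\max_{x\in P_i}|\langle g_{ik},x\rangle|$ to have spectral radius below $1/3$. This is automatic if the dependencies are acyclic.

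A *state* is a choice of one vertex $x_i$ in each module. It determines the *values* $z_i$ through the equations $z_i=f_i(x_i;z)$. An affine function of the values is a *signal*.

**Lemma 3.** *There is a non-degenerate linear program with the same columns, number of equations and feasible bases as $\prod_iP_i$, with the following property. In every state, a column of $P_i$ has the reduced cost that it has in $P_i$ for the objective $f_i(\cdot\,;z)$, with $z$ held at its current value.*

*Proof.* Choose $\beta>0$ with $\Gamma^{\mathsf T}\beta\le\beta/3$. Maximize $\sum_i\langle c_i,X_i\rangle$ subject to $X\ge0$ and $A_kX_k=\phi_kb_k$, where $\phi_k$ abbreviates $\beta_k+\sum_i\langle g_{ik},X_i\rangle$.

Since $P_k$ is bounded, every feasible $X$ has the form $X_k=\phi_kx_k$ with $x_k\in P_k$. For any choice of the $x_k$, the resulting equations for $\phi$ have a unique solution, and the Neumann series gives $|\phi-\beta|\le\beta/2$. Hence $x\mapsto X$ is a bijection that preserves supports.

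Let $y_i$ be the basic dual solution in $P_i$ for $f_i(\cdot\,;z)$, so that $\langle y_i,b_i\rangle=z_i$. With these multipliers, the reduced costs of $X_i$ are $c_i+\sum_kz_kg_{ik}-A_i^{\mathsf T}y_i$. They vanish on the basis, so they are the true reduced costs. ∎

**Proof of the lower bound in Theorem 1.** Put $\ell=\ln n$. Define
$$w_1=\lceil\ell\rceil,\qquad W_g=w_1+\dots+w_g,\qquad w_{g+1}=\lceil W_g/\ell\rceil,$$
and use the indices $g$ with $W_g\le n/\ell^{C}$, for a large $C=C(r)$. There are $O(\ell^2)$ of them. Since $W_{g+1}/W_g\le1+2/\ell$, we have $\sum_gw_g/W_g\ge\ell-O(\ln\ell)$.

We define $r$ simplices in turn, with the convention $z_0=0$. Let $\zeta_1<\dots<\zeta_Q$ be all possible values of $z_{i-1}$, and let $\kappa>0$ be smaller than the gaps between them. Simplex $i$ has a null vertex of value $0$. It also has vertices $(q,g)$ of weight $w_g$ and value
$$M^q(z_{i-1}-\zeta_q+\kappa)-g .$$
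For large $M$, when $z_{i-1}=\zeta_q$, the *block* $(q,\cdot)$ is better than all other vertices, and all later blocks are negative. There are $\ell^{O(1)}$ blocks, with an exponent independent of $C$. So we can choose $C$ and positive weights for the null vertices to make the total weight $n$.

Start at the null vertices. By induction on $i$, no value $z_i$ ever decreases, so a negative vertex is never entered. Therefore, whenever $z_{i-1}$ increases, simplex $i$ is outside its new best block.

Fix $g_1,\dots,g_r$. Suppose that each simplex $j<i$ is at index $g_j$ of its best block, and that simplex $i-1$ has just arrived there. Consider the columns of index at most $g_j$ in the best block of simplex $j$, for all $j\le i$. With probability $w_{g_i}/(W_{g_1}+\dots+W_{g_i})$, the first of them to be drawn is index $g_i$ of simplex $i$. It then enters before any earlier simplex moves.

Different tuples lead to different vertices. The expected number of pivots is thus at least
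$$\sum_{g_1,\dots,g_r}\prod_{i=1}^r\frac{w_{g_i}}{W_{g_1}+\dots+W_{g_i}}=\frac1{r!}\Big(\sum_g\frac{w_g}{W_g}\Big)^r\ge\frac{\ell^r}{r!}-O(\ell^{r-1}\ln\ell).$$
The equality follows by symmetrizing, using $\sum_{\pi\in S_r}\prod_i(a_{\pi(1)}+\dots+a_{\pi(i)})^{-1}=\prod_ia_i^{-1}$. ∎

## 3 The upper bound

In this section $\ell=\ln n$, and constants may depend on $r$.

**Systems.** A *system of rank $r$* has a ground set of at most $n$ elements and a linearly ordered family of $r$-subsets, called *bases*. Each basis $B$ has a set $V(B)$ of *violators*, disjoint from $B$, such that
$$B'>B\quad\Longrightarrow\quad B'\cap V(B)\ne\emptyset. \tag{1}$$
The *states* are the bases and a last state $\top$, which has no violators. Each $e\in V(B)$ has a successor, which is $\top$ or a later basis inside $B\cup\{e\}$. Every element *rings* at the times of an independent Poisson process of rate $1$. When a violator rings, the walk *pivots* to its successor.

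An orientation as in Theorem 1 gives a system whose pivots follow Random-Edge. Sort the feasible bases topologically, and let $V(B)$ be the improving columns. If $B'$ misses $V(B)$, then $B$ is the sink of the face supported on $B\cup B'$, so $B'\le B$. This proves (1).

For $S\subseteq K$, the sets $B\setminus S$ with $B\cap K=S$ form a *restricted system* of rank $r-|S|$. Its violators are $V(B)\setminus K$, and successors outside the family become $\top$. The case $K=S=\{e\}$ describes the walk during one *stay* of $e$ in the basis, including the pivot that ends the stay.

We also have
$$\#\{B\supseteq S:\ |V(B)|\le k\}\le(k+1)^{r-|S|}. \tag{2}$$
Indeed, all these bases but the first contain a violator of the first, so we can use induction on $r-|S|$.

**Lemma 4.** *From any start, the expected time to reach a state with at most $k$ violators is $O(1/k)$.*

*Proof.* We use induction on $r$; rank $0$ is clear. Let $k\ge1$, and suppose that a set $K$ with $|K|\le k$ meets every basis after the start $B_0$. Call a state a *goal* if it has at most $k/2$ violators.

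It suffices to reach a goal in time $O(1/k)$ with probability $\Omega(1)$. Repeated attempts then give expected time $O(1/k)$. The violators of the goal serve as the next $K$, and the lemma follows by summing a geometric series, beginning with the whole ground set.

*One move.* Call a state *light* if it has at most $2k$ violators. From a non-goal $B\ge B_0$, a pivot occurs within time $2/k$ with probability at least $1/2$. Suppose that afterwards the rings of $K$ are ignored. The intersection of the basis with $K$ is non-empty and can only shrink, so the walk passes through at most $r$ restricted systems of lower rank. It therefore reaches a light state in expected time $O(1/k)$. Independently, $K$ is silent for time $O(1/k)$ with probability $\Omega(1)$.

So there are $\lambda=O(1/k)$ and a constant $p_0>0$ with the following property. A *segment*, meaning the record of all rings in a time interval of length $\lambda$, leads from $B$ to a later light state with probability at least $p_0$. We say that it *takes* $B$ to the first such state.

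*A short path that reuses segments.* Sample independent segments $\omega_1,\dots,\omega_M$. For $I\subseteq[M]$ with $|I|\le r$, form an increasing list $\mathcal C_I$. It consists of $B_0$, $\top$, and all light bases after $B_0$ whose elements lie in $B_0$ or ring in some $\omega_i$ with $i\in I$. By (2),
$$\mathbb E|\mathcal C_I|\le2+\sum_{S\subseteq B_0}\big((2k+1)r\lambda\big)^{r-|S|}=O(1).$$
The segments outside $I$ are independent of $\mathcal C_I$. Except with probability $O(M^r(1-p_0)^{M-r})$, every non-goal in every $\mathcal C_I$ is therefore taken somewhere by an $\omega_i$ with $i\notin I$. Choose constants $M$ and $J$ such that, with probability at least $1/2$, this holds and $\sum_I|\mathcal C_I|\le J$.

On that event there is a path $B_0<B_1<\cdots$ to a goal with at most $J$ moves, in which $\omega_{i_s}$ takes $B_{s-1}$ to $B_s\in\mathcal C_{I_s}$, and
$$I_0=\emptyset,\qquad i_s\notin I_{s-1},\qquad I_s\subseteq I_{s-1}\cup\{i_s\}.$$
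Its *pattern* records the $i_s$, the $I_s$, and the position of each $B_s$ in $\mathcal C_{I_s}$. There are $O(1)$ patterns, so some fixed pattern describes a path to a goal with probability $p=\Omega(1)$.

*Removing the reuse.* Take independent copies $\omega_i^1,\dots,\omega_i^J$ of each segment. Apply Jensen's inequality once for each $i$. With probability at least $p^{J^M}$, the pattern is valid for all $J^M$ choices of one copy per index.

Drive move $s$ of the walk by $\omega_{i_s}^s$, cut off when it reaches a new light state. These segments are independent and are cut at stopping times, so the walk has the correct law. On the event above, after move $s$ it is at the prescribed position of the list $\mathcal C_{I_s}$ formed from the most recently used copies. This follows by induction: since $i_{s+1}\notin I_s$, those copies and $\omega_{i_{s+1}}^{s+1}$ belong to a common choice. Hence a goal is reached within time $J\lambda$. ∎

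By Markov's inequality and restarting, the time in Lemma 4 exceeds $t$ with probability $O(e^{-\Omega(kt)})$.

**Lemma 5.** *(a) The expected number of pivots is $O(\ell^r)$.*

*(b) If $r\ge1$ and a set of at most $k$ elements meets every basis after the start, then the expected number of pivots within time $t$ is $O(\ell^{r-1}\ln(2+kt))$.*

*Proof.* Rank $0$ allows at most one pivot. For $r\geq1$, divide the walk into stages $i=0,1,\dots$, where stage $i$ ends on reaching at most $k/2^{i+1}$ violators. For (a), take $k=n$.

By (1), there is a set $K$ of size at most $k/2^i$ such that every pivot of stage $i$ but the first belongs to a stay of an element of $K$. The stage has expected duration $O(2^i/k)$, so it meets $O(1)$ such stays in expectation. By induction it has $O(\ell^{r-1})$ expected pivots. This gives (a).

For $i\ge1$, stage $i$ makes a pivot within time $t$ with probability at most $\min(1,kt/2^i)$. Apply the preceding bound after that pivot and sum over $i$ to get (b). ∎

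Let $N_r(t)$ be the largest expected number of pivots within time $t$, over all systems of rank $r$ and all starts.

**Lemma 6.** *For $r\ge2$ and $t>0$, the expected number of pivots during $[t,2t]$ is at most*
$$(\ln2)\,N_{r-1}(2t)+O(\ell^{r-2}\ln^2\ell).$$

*Proof.* Put $\rho=t/\ell^{r+2}$, $k=\ell^{r+4}/t$ and $\Lambda=C\ln\ell$, with $C$ large. Call a state *calm* if it has at most $k$ violators. Except with probability $O(\ell^{-2})$, both of the following hold:

- By time $t/2$ the walk visits a state with at most $\Lambda/t$ violators. Let $K$ be the violator set of the first such state.
- The walk is in a calm state at some time in $[t-\rho,t]$.

By Lemma 5(a), the exception contributes $O(\ell^{r-2})$ pivots. Otherwise, all pivots in $[t,2t]$ except possibly one belong to stays of elements of $K$.

Call an element *hot* if it violates every calm state of the system up to and including the current state, and *cold* otherwise. The hot sets form a decreasing chain, so they are initial segments of a fixed ordering of the ground set. Let $U_s$ be the hot set at time $s$.

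*Cold elements.* Once $e$ is cold, a set of at most $k$ elements other than $e$ meets all later bases. By Lemma 5(b), the rest of a stay of $e$ contributes $O(\ell^{r-2}\ln\ell)$ expected pivots in $[t,2t]$. In expectation, at most $r+\Lambda$ stays of elements of $K$ meet this interval. Their total is within the error term.

*Hot elements.* No element of a calm basis is hot. So a stay in which $e$ is hot at some time in $[t,2t]$ began after time $t-\rho$, with a ring of the hot element $e$. Each such stay contributes at most $N_{r-1}(2t)$ expected pivots. For $e\in K$, the expected number of these rings is at most
$$\int_{t-\rho}^{2t}\mathbb E\min\big(|U_s|,\lfloor\Lambda/t\rfloor\big)\,ds. \tag{3}$$

Call a ring of $e$ *wasted* if $e$ is hot at time $\rho$ after it. We claim that a ring in state $B$ is wasted with probability at most $\rho|V(B)|+O(\ell^{-2})$. This is trivial if $B$ is not calm, or if $B$ is calm and $e\notin V(B)$. Otherwise a pivot occurs. By (1), all following bases contain $e$ until another element of $V(B)$ rings. That happens within time $\rho$ with probability at most $\rho|V(B)|$. By Lemma 4, a calm state is reached within time $\rho$, except with probability $O(1/(k\rho))=O(\ell^{-2})$. If this state contains $e$ or is $\top$, then $e$ is cold. The claim follows.

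Let $j\le\Lambda/t$, and consider the first $j$ elements of the ordering. The expected time integral of $|V|$ equals the expected number of pivots. So the expected number of wasted rings of these elements up to time $2t$ is
$$j\cdot O(\rho\ell^r+t\ell^{-2})=O(\Lambda\ell^{-2}).$$
If $|U_s|\ge j$, then all their rings before time $s-\rho$ were wasted. Hence
$$\Pr[|U_s|\ge j]\le e^{-j(s-\rho)}+O(\Lambda\ell^{-2}).$$
Summing over $j$ bounds the integrand of (3) by $1/(s-\rho)+O(\Lambda^2/(t\ell^2))$. Thus (3) is at most $\ln2+O(1/\ell)$. Since $N_{r-1}=O(\ell^{r-1})$, the lemma follows. ∎

**Proof of the upper bound in Theorem 1.** We claim that
$$N_r(t)\le\frac{\ln^r(nt)}{r!}+O(\ell^{r-1}\ln^2\ell)\qquad(1/n\le t\le\ell).$$
In rank $1$, every later basis is a violator. A pivot to a basis is therefore a strict record among the bases that have rung, which gives $N_1(t)\le\ln(nt)+O(1)$. For $r\ge2$, sum Lemma 6 over $[t/2,t],[t/4,t/2],\dots$, down to time $2/n$, before which there are $O(1)$ expected rings. By induction, the main terms form a Riemann sum of step $\ln2$ for $\int_0^{\ln(nt)}u^{r-1}\,du/(r-1)!$. This proves the claim.

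Finally, the walk is unfinished at time $\ell$ with probability $O(e^{-\Omega(\ell)})$. By Lemma 5(a), later pivots contribute $o(1)$. ∎

## 4 Construction

We turn to Theorem 2. By (1), improving columns that belong to much later vertices cannot be avoided. At an almost degenerate vertex, however, one such column moves the point only slightly. It can be expelled before a second one arrives, provided that a small term of the objective keeps changing sign. A network that supplies these changes is a *timer*. A timer lets us run a counter reliably, and the parity of the counter is a much better timer.

**Timers.** We now let objectives and signals depend affinely on an *input* $a\in\mathbb R^4$ as well. The input is in *mode* $i$ if it lies within a fixed positive tolerance of the unit vector $e_i$. The tolerance may depend on the network.

An *$(m,G)$-timer* is such a network, with drawing probabilities that are positive multiples of $1/G$, and with an *output* signal $\sigma$. A state is *positive* or *negative* if $\sigma=1$ or $\sigma=-1$, respectively, for the input $e_4$. We require the following from every start, against every adversary who chooses inputs and breaks ties without seeing future draws:

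> Suppose that modes 1, 2, 3 are supplied in turn, for at least $G$ steps each, followed by mode 4. Then, with probability at least $1-1/m$, any $G$ consecutive steps among the first $m^{140}G$ steps of mode 4 produce both a positive and a negative state.

**Lemma 7.** *For large $m$ there is an $(m,2m^{426})$-timer.*

*Proof.* Let $k=m^{142}$ and $G=2k^3$. Take $k^2$ segments $0\le\xi_q\le1$ with objectives $y_q\xi_q$, where $y_1=2a_4-1$ and $y_{q+1}=2z_q-1$. Draw the $2k^2$ columns uniformly, and put $\sigma=1+2\sum_q(-1)^qz_q$.

Modes 1–3 drive all segments to $0$. In mode 4 they move to $1$ in order, and each move reverses $\sigma$. A window of $k^3$ steps misses some column with probability at most $2k^2e^{-k/2}$, so a union bound covers all relevant windows. The expected number of moves in $m^{140}G$ steps is at most $k^2/m^2$. So the segments are used up with probability at most $m^{-2}$. ∎

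**Proposition 8.** *Let $m$ exceed a suitable absolute constant, and let $430\le L\le m$ and $G\le2^m$. Every $(m,G)$-timer can be extended by $O(L)$ equations to an $(m^2,m^{146}G)$-timer. From a suitable state, with input $e_4$, the new timer makes at least $m^L$ pivots with probability at least $1/2$.*

The rest of this section describes the extension. From now on $\sigma$ is the output of the old timer, and $a$ is the input of the new one.

**A code.** Choose $10L$ vectors in $\{0,1\}^L$ such that any $9L$ of them span $\mathbb F_2^L$, and hence $\mathbb R^L$. Random vectors work, by the Gilbert–Varshamov argument: a non-zero functional is non-zero on at most $L$ of them with probability at most $e^{-3.2L}<2^{-L}$. Let $\mathcal V$ be the list of these vectors and their negatives.

**The counter.** A *gate* is a family of nonnegative variables $\lambda_j$, called *labels*, with sum $1$. The counter is a single module with two *registers* $\iota\in\{0,1\}$.

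Each register has $L$ *digit gates* with labels $0,\dots,m$. Their means $\sum_jj\lambda_j$ form its vector $x=(x_0,\dots,x_{L-1})$. Put $Y_\iota=1+\iota+2\sum_ix_im^i$. Four nonnegative variables $h,\bar h,s_0,s_1$ satisfy
$$h+\bar h=2m^L-\tfrac12,\qquad h+s_0=Y_0,\qquad h+s_1=Y_1 .$$
They occur in no other equations, so they are never all basic.

Each register also has a *brake* for every $v\in\mathcal V$. A brake consists of two gates, indexed by $\pm$, with labels $-Lm,\dots,Lm$. Each of these gates has a *slack* $s_\pm\ge0$, which we count among its variables. The brake also has two *controls* $u_\pm\ge0$. Its further equations are
$$u_++u_-=1,\qquad\sum_jj\lambda_{\pm,j}-s_\pm=\langle v,x\rangle-\epsilon-\delta u_\pm .$$
The last expression is the *level* of the gate. It is always below the top label.

Each brake has its own generic offset $\epsilon\in(0,\epsilon_0)$, and $0<\delta<\epsilon_0$. By the spanning property, we can choose $\epsilon_0$ so small that the following holds.

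> **(P)** Let $d\in\mathbb Z^L$. If $\langle v,x-d\rangle\le2\epsilon_0$ for all but at most $L$ members of $\mathcal V$, then $|Y_\iota(x)-Y_\iota(d)|<1/8$, and every level in the register is within $1/2$ of its $\langle v,d\rangle$.

The objective of the counter is
$$(2a_4-1)h+\eta\Big[\sum_{\text{digit gates}}\sum_j\big(-\beta j-(m+2)^{-j}\big)\lambda_j+\gamma\sum_{\text{brake gates}}\sum_j\Big(\alpha j-\frac{j^2}{8Lm}\Big)\lambda_j+\sigma\sum_{\text{brakes}}(u_+-u_-)\Big].$$
Each digit gate has a signal $\beta$, and each register has a signal $\alpha$. We specify them below.

We first choose $\gamma>0$ small and fix all other constants. Then we choose $\eta>0$ and the new input tolerance small, and finally $\delta\ll\eta$. The symbol $o(1)$ refers to these last choices. All signals stay bounded as these parameters tend to zero.

**Lemma 9.** *The counter is non-degenerate, and at every vertex:*

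*(a) each control is $0$, $1/2$ or $1$, and each gate has at most two basic variables;*

*(b) $h$ is within $O(\delta)$ of a finite set that does not depend on $\delta$;*

*(c) if $u_\pm=0$ and $\pm\sigma\ge1/4$, then $u_\pm$ is improving.*

*Proof.* Work in the $(2L+1)$-dimensional space of $h$ and the two vectors $x$. The *walls* are the hyperplanes $x_i=j$, $h=0$, $\bar h=0$, $h=Y_\iota$ and $\langle v,x\rangle=j+\epsilon$, where $j$ ranges over the relevant labels.

Walls with a common point have independent normals. A dependence involving a brake wall is excluded by genericity. Any other dependence would make $h$ two of the following at once: zero, a non-integer, an odd integer, a positive even integer.

A feasible point *touches* a brake wall if it satisfies its equation up to $\delta$. It touches another wall if it lies on it. For small $\delta$ the touched walls have a common point, so there are at most $2L+1$ of them.

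If no wall is touched, then each digit gate has at least two positive variables, each brake has at least five, and $h,\bar h,s_0,s_1$ are positive. Each touched wall lowers this count by at most one. For a brake this holds because, if both gates have just one positive variable, then both levels are integers and $u_+=u_-=1/2$. With $b$ brakes, at least
$$4L+4+5b-(2L+1)=2L+3+5b$$
variables are therefore positive. This is the number of equations. At a vertex all these estimates are equalities, which gives (a) and (b).

For (c), let $u_\pm$ enter at unit speed. The controls of the other brakes stay fixed. So do the linear forms of all touched walls, except that the form of this brake may move at speed $\delta$. These $2L+1$ forms determine $h$ and both vectors $x$. By (a), all variables other than the two controls thus move at speed $O(\delta)$. The reduced cost is $\pm2\eta\sigma+O(\delta)>0$. ∎

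**Readers.** Given a signal $s$, thresholds $\theta_1<\dots<\theta_k$ and numbers $\psi_0,\dots,\psi_k$, put $l_j(s)=\sum_{i\le j}(s-\theta_i)$. A *reader* consists of two simplices, with vertex values $l_j(s)$ and $l_j(s)+\kappa\psi_j$. Suppose that $s$ stays between $\theta_j$ and $\theta_{j+1}$, bounded away from both, where $\theta_0=-\infty$ and $\theta_{k+1}=\infty$. For small $\kappa>0$, vertex $j$ is then the unique optimum of both simplices. Once both columns have been drawn, the reader has *settled*: the difference of its values, divided by $\kappa$, is exactly $\psi_j$.

By Lemma 9(b), we can fix $\vartheta\in(1/4,3/4)$ such that $h+\vartheta$ is bounded away from the integers at all vertices. In mode 4 the *count* is $t=\lfloor h+\vartheta\rfloor$. It never decreases, because a pivot can lower $h$ only by $O(\eta)$. In modes 1–3 the counter has value at most $o(1)$, and we put $t=0$.

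Only counts below $2m^L$ will matter. Write
$$t=\iota+2\sum_id_im^i,\qquad\iota\in\{0,1\},\quad0\le d_i<m,$$
so that $Y_\iota(d)=t+1$. A cascade of $L+1$ readers, with at most $m$ thresholds each, extracts $d_{L-1},\dots,d_0,\iota$. Each reads the value of the counter plus $\vartheta$, minus the contribution of the higher digits, and returns $0$ below its first threshold. One more reader tests whether $t\ge1$. The output of the new timer is $2\iota-1$.

**Fuses and switches.** There are two *chains*, numbered $0$ and $1$, with $64L$ links each. If $t\ge1$, chain $\iota$ is *active*. Otherwise neither is.

Link $q$ has a *drive* $y_q$ and two modules:

- Its *switch* is a segment $0\le\xi\le1$ with objective $y_q\xi$ and value $z_q'$. It is *on* at $\xi=1$.
- Its *fuse* is the quadrilateral with vertices $O=(0,-\eta/2)$, $F_\pm=(\pm1,0)$ and $Z=(0,1)$. It has objective $\eta\sigma_q\xi_1+y_q\xi_2$ and value $z_q$, and it is *blown* at $Z$.

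Here $\sigma_q=\sigma+C_0z'_q$, where $C_0$ exceeds $|\sigma|+2$ in all states and modes of the old timer. The readers supply $y_1=1$ to an active chain and $y_1=-1$ to an inactive one. We set $y_{q+1}=2z_q-1$.

The columns of a fuse are the slacks of its four sides. The column $p_\pm$ makes the moves $O\to F_\pm$ and $F_\mp\to Z$. These two columns are *slow*, and the other two make the reverse moves. The move $O\to F_\pm$ is improving exactly when $\pm\sigma_q>-y_q/2$.

Once the readers have settled, the drive is $1+o(1)$ up to and including the first unblown fuse of the active chain. We call that fuse *current*. All other drives are at most $-1+o(1)$.

A state is *clean* if the readers have settled, and all links of negative drive have an unblown fuse and a switch that is off. Cleanness persists while the count is unchanged. In a clean state, blown fuses have value $1+o(1)$ and the others have value $o(1)$. The number $p$ of blown fuses is the *position*.

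**Commands.** In clean states, any function of $(\iota,p)$ is, up to $o(1)$, a linear combination of the fuse values and the two activity indicators. This combination is $o(1)$ when $t=0$. We may therefore wire the following rules.

The old timer receives mode $1+(p\bmod4)$. Each register receives one of three commands:

| command | $\alpha$ | $\beta$ for digit $i$ |
|---|---|---|
| open | $1$ | $(m+2)^{-d_i}-1$ |
| write | $1$ | $(m+2)^{-d_i}$ |
| close | $-1$ | $(m+2)^{-d_i}$ |

A chain is divided into four *phases* of $16L$ links. The phase of the current fuse determines the commands:

| phase | 1 | 2 | 3 | 4 |
|---|---|---|---|---|
| register $\iota$ | open | write | close | close |
| register $1-\iota$ | close | close | close | open |

In modes 1, 2, 3, register $0$ receives open, write, close respectively, and register $1$ receives open. This is arranged by adding linear terms in $a_1,a_2,a_3$.

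Order the parts as counter, readers, chains, old timer. Every dependence on a later part carries the factor $\eta$. At $\eta=0$, the matrix $\Gamma$ is thus block triangular, and its only non-zero diagonal block is that of the old timer. Hence we have a network for small $\eta$.

**Probabilities.** A step draws as follows, and is idle with the remaining probability.

| event | probability |
|---|---|
| a given slow column of a fuse | $\mu=m^{-80}/G$ |
| a given brake label | $m^{-125}/G$ |
| the column that turns a given switch on | $m^{-141}/G$ |
| any other given new column (called *fast*) | $m^{-4}$ |
| a step of the old timer | $m^{-4}$ |

There are at most $m^3$ fast columns and $m^4$ brake labels, so the total is below $1$. All column probabilities are multiples of $1/(m^{146}G)$. We have added $O(L)$ equations.

## 5 Analysis

Put
$$\theta=m^{89}G,\qquad D=m^{140}G,\qquad\Delta=m^{145}G.$$
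A probability $e^{-\Omega(m^2)}$ is *negligible*. It stays so after a union bound over $m^{O(L)}G^{O(1)}$ events.

**Writing a register.** Consider the words of three columns in which at most one column is a brake label and the others are fast. A period of $D$ steps is *rich* if each of its quarters contains every such word as consecutive draws. Each word has probability at least $m^{-133}/G$, so richness fails with negligible probability.

If a brake gate has two basic variables, they span its two equations. A pivot with one of its columns is then *local*: it changes nothing outside the gate. We list the relevant local pivots, writing $s$ for the slack and $j<k$ for labels.

- Under open or write, the label costs increase. At $\{j,k\}$ the slack is improving and leads to $\{k,s\}$. At $\{k,s\}$ exactly the higher labels are improving.
- Under close, the label costs decrease and are strictly concave. At $\{k,s\}$ exactly the lower labels are improving. At $\{j,k\}$ the improving columns are exactly the labels strictly between $j$ and $k$.

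There are no ties in these cases. A register is *free* if all its gates use only their top label. Then all its slacks, including $s_\iota$, are positive. It is *locked at $d$* if, in every brake gate, the highest basic label is $j^*=\langle v,d\rangle$.

**Lemma 10.** *Consider clean states with a constant count $t$.*

*(a) Under open, a register becomes free within three quarters of a rich period, and stays free.*

*(b) Suppose that register $\iota$ is free and then receives write and close, each for a time containing a rich period. If $h<t+1$ throughout, it ends up locked at $d$.*

*Proof.* (a) For a brake gate, use the word (slack, top label, slack). After the first letter, only one label $k$ is basic, and the slack has reduced cost at most $0$. Replacing $k$ by the top label, with the slack making up the difference, is a direction of positive gain. So the top label is improving unless it is already basic. After it enters, the gate uses the top label together with $k$ or with the slack. The third letter leaves only the top label and the slack, and this is stable.

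From the second quarter on, the brake slacks absorb changes of $x$ at no cost. So at most $L+1$ of the digit labels and $s_\iota$ are basic. The digit costs increase with the label. If a digit gate has two basic labels, then $s_\iota$ is improving and replaces the lower one. The same argument now applies to the word ($s_\iota$, top label of the leading digit, $s_\iota$), and gives $x_{L-1}=m$. This forces $s_\iota>0$. The digit gates then move independently, and reach their top labels in the third quarter.

(b) Under write, label $d_i$ is the unique best label of digit $i$, and every label below $d_i$ is worse than every label from $d_i$ upwards. Thus $x\ge d$ and $s_\iota>0$ throughout, and $x$ reaches $d$.

Under close, all levels lie in $(j^*-1,j^*)$, so every brake gate has two basic variables. The brakes change the reduced cost of a digit label by only $O(\gamma\eta)$. For small $\gamma$ we therefore keep $x=d$. Local pivots never raise the highest basic label, and drawing $j^*$ lowers it to $j^*$. ∎

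**Rounds.** Round $1$ starts with mode 4, in a state with $h=0$. For $t\ge2$, round $t$ starts when the count becomes $t$. It ends when the count exceeds $t$ or the whole chain has blown. We regard the initial steps of round $1$, where the count is still $0$, as unclean.

Within a given period, a *collision* is a draw of a brake label at most $2\theta$ steps after another such draw. A round is *regular* if it has the following properties.

1. It is clean after at most $m^8$ steps, and at most $L$ fuses blow before that.
2. It lasts at most $\Delta$ steps.
3. In any $\theta$ consecutive clean steps, each control $u_\pm$ is drawn at a moment when $\pm\sigma\ge1/4$.
4. Each completed phase contains a rich period of clean steps.
5. The $2\Delta$ steps from its start contain fewer than $L$ collisions.

**Lemma 11.** *A round whose chain starts unblown is regular with probability at least $1-m^{-2L}$, conditionally on the past.*

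*Proof.* Up to a negligible probability, every window of $m^6$ steps that we consider contains every fast column and a step of the old timer.

*Property 1.* At $h=0$, both $s_0$ and $s_1$ are basic, so in round $1$ the first draw of $h$ makes the count positive. The readers then settle in turn, and the links of negative drive are reset. This takes at most $(L+3)m^6\le m^8$ steps. These steps contain $L$ slow draws with probability at most $(m^{10}\mu)^L$.

*Property 2.* We use the following observation about the current fuse.

> **(F)** If $\sigma_q<1/3$ throughout a period in which $p_-$ and later $p_+$ are drawn, then the fuse blows. The same holds if $\sigma_q>-1/3$ and the order is reversed.

Indeed, after $p_-$ the fuse is at $Z$ or $F_-$, and it cannot return from $F_-$ to $O$. Up to a negligible probability, within $m^{143}G$ steps the current fuse blows or its switch is turned on. In the second case $\sigma_q>1$, and by (F) the fuse blows within $m^{83}G$ more steps. Sum over the $64L$ links.

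*Property 3.* By symmetry, fix a control $u_+$. Say that *progress* occurs when $u_+$ is drawn with $\sigma\ge1/4$, the current switch is turned on, the current fuse blows, or the round ends.

With probability at least $1/4$, a period of $2/\mu$ steps contains $p_-$ and $p_+$ in a prescribed order. By (F), whether the switch is on or off, a suitable order forces progress or a moment with $\sigma\ge1/4$. The first such moment is followed by a draw of $u_+$ with probability $m^{-4}$. So $2/\mu+1$ steps give progress with conditional probability at least $m^{-4}/4$.

Up to a negligible probability, every $m^{87}G$ clean steps therefore contain progress. The last three kinds of progress occur only $O(L)$ times in a round, which gives property 3. This argument does not assume that the old timer works.

*Property 4.* A *trial* is a group of four consecutive links that supply modes 1, 2, 3, 4. It *fails* if its fourth fuse blows within $D$ steps of becoming current. Consider a trial that starts in a clean state, and put $\tau=m^{13}G$. We exclude the following events.

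- A slow column of one of the four fuses is drawn within $\tau$ steps of that fuse becoming current. This has probability at most $8\mu\tau$. Otherwise modes 1–3 each last for at least $G$ steps of the old timer.
- The old timer violates its guarantee. This has probability at most $1/m$.
- The fourth switch is turned on during the $D$ steps. This has probability at most $1/m$.
- During the $D$ steps, two slow draws of the fourth fuse are at most $\tau$ apart. This has probability at most $4\mu^2\tau D=4m^{-7}$.

Now any $\tau$ consecutive steps among the $D$ steps give $m^7$ occasions with $\sigma_q=1+o(1)$, and as many with $\sigma_q=-1+o(1)$. Up to a negligible probability, each fast column of the fuse is drawn immediately after an occasion of each kind. This returns the fuse from $F_\pm$ to $O$. So every slow draw finds the fuse at $O$, and it does not blow.

Hence a trial fails with conditional probability at most $3/m$. By property 1, a completed phase has at least $3L$ trials that start clean. All of them fail with probability at most $(3/m)^{3L}$. Otherwise the phase contains $D$ clean steps, which are rich up to a negligible probability.

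*Property 5.* Any $L$ collisions give at least $L/2$ disjoint pairs of label draws, each pair at most $2\theta$ apart. A step draws a brake label with probability at most $m^{-121}/G$. So the probability in question is at most
$$\big(2\Delta\cdot2\theta\cdot m^{-242}G^{-2}\big)^{L/2}=(4m^{-8})^{L/2}.$$
For large $m$, the failure probabilities sum to less than $m^{-2L}$. ∎

**Lemma 12.** *Suppose that a register is locked at a vector $d$ with $Y(d)=t$ when phase 4 of round $t-1$ begins, or when round $1$ begins if $t=1$. If the rounds concerned are regular, then $|Y-t|<1/8$ from that moment through phase 3 of round $t$.*

*Proof.* The register receives close throughout, except in the unclean beginning of round $t$. Declare a brake *spoiled* once one of its labels is drawn in a collision, in the unclean period, or in the $\theta$ steps before that period. All draws of the last two kinds, except the first, are collisions. So at most $L$ brakes are spoiled.

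Call a label above $j^*$ *high*. We show by induction over the steps that every unspoiled brake satisfies two conditions:

- The label $j^*$ is basic in both gates.
- At most one high label is basic, and it was drawn within the last $\theta$ steps.

A new high label can enter an unspoiled brake only if none is present, since otherwise its draw is a collision. After any pivot, each unspoiled brake therefore has a gate of level at most $j^*$. This gives $\langle v,x-d\rangle\le2\epsilon_0$. By (P), $|Y-t|<1/8$, and all levels are within $1/2$ of their $j^*$.

In particular, a gate cannot be left with a single variable other than $j^*$. So only a local pivot could remove $j^*$. Under close, a local pivot at $\{j^*,s\}$ inserts a lower label, which replaces $s$. At $\{j^*,k\}$ it inserts a label between the two, which replaces $k$. In the unclean period, an unspoiled brake has no high label and only a slack can enter its gates. This also keeps $j^*$.

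It remains to expel high labels in time. Suppose that one is basic in gate $+$; the other case is symmetric. That gate has level above $j^*$, while gate $-$ has level at most $j^*$. Hence $u_+<u_-$, and $u_+=0$ by Lemma 9(a). By property 3 and Lemma 9(c), $u_+$ enters within $\theta$ steps, unless the label has already left. Then $u_+\ge1/2$, so the high label is no longer basic. ∎

**Proof of Proposition 8.** Supply modes 1, 2, 3 for at least $m^{146}G$ steps each. Up to a negligible probability, the state becomes clean early in mode 1, and each mode contains a rich clean period. In mode 1 both registers become free. A draw of $\bar h$ then gives $h=0$, which persists until mode 4. By Lemma 10(b), mode 4 starts with register $0$ locked at the zero vector, so $Y_0=1$. Both chains are unblown.

We continue by induction, as long as the rounds are regular. In round $t$, Lemma 12 gives $h\le Y_{1-\iota}<t+1/8$ during phases 1–3. These phases are therefore completed. By property 4 and Lemma 10, they lock register $\iota$ with $Y_\iota=t+1$. Lemma 12 now applies to that register.

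Phase 4 cannot be completed. Otherwise register $1-\iota$ would become free during it. Then $s_{1-\iota}$, $h$ and $\bar h$ would be positive, forcing $s_\iota=0$ and $h=Y_\iota>t+7/8$. The round would already have ended. So the round ends by an increase of the count. The new count is exactly $t+1$, since $h\le Y_\iota<t+9/8$. The other chain is unblown, because the preceding state was clean.

By Lemma 11, the first $m^L$ rounds all proceed in this way with probability at least $1-m^{-L}$. Each contains a pivot and lasts between $D$ and $\Delta$ steps. Their clean states have alternating outputs. So any $m^{146}G\ge3\Delta$ consecutive steps produce both signs, for a total of at least $m^LD\ge(m^2)^{140}m^{146}G$ steps. The total failure probability is below $m^{-2}$. ∎

**Proof of Theorem 2.** Start from Lemma 7 with a large constant $m_0$, and apply Proposition 8 repeatedly with $L=430$. This gives $(m_i,G_i)$-timers with $O(i+1)$ equations, where
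$$m_i=m_0^{2^i},\qquad G_i\le G_0m_i^{146}\le m_i^{600}\le2^{m_i}.$$
Take the largest $i$ for which there are at most $r/2$ equations and $m_i^{746}\le n/2$. Then
$$m_i\ge\min\{2^{2^{c_1r}},n^{c_1}\}$$
for an absolute constant $c_1>0$.

Apply Proposition 8 once more with $L=\lfloor c_2r\rfloor$, where $c_2$ is small enough to keep the number of equations below $r$. The condition $430\le L\le m_i$ holds when $r_0\le r\le n^c$, for suitable $r_0$ and $c$.

By Section 2 we obtain a simple polytope with at most $n/2$ facets and corank below $r$, on which Random-Edge makes at least $m_i^L/2$ expected pivots. Taking products with simplices brings the corank to exactly $r$ and the number of facets to exactly $n$, without shortening the walk. After decreasing $c$, this is the stated bound. ∎

## 6 Conclusion

**Outlook.** Theorems 1 and 2 confirm the change of behavior suggested in [8], and show that it has happened by corank $O(\log\log n)$. They do not show that it happens no earlier, because the constant in our error term grows extremely fast with $r$. We have also not treated $r>n^c$. There it is natural to ask whether $T(n,r)=(n/r)^{\Theta(r)}$ up to $r=n/2$.

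**Remark on the polytopes.** Grid polytopes are asymptotically worst for fixed corank. Our proof of Theorem 2 uses other polytopes: in a brake, a high label enters without displacing the correct one, which a simplex factor does not allow. We have not tried to optimize the constants of that construction.
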